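\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathscr O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}

\title[The Bernstein--Sato polynomial of the theta divisor]
{The Bernstein--Sato polynomial of the theta divisor of $G$-bundles on the projective line}
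\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple, simply connected complex group, and let $\Theta$ be the divisor of nontrivial bundles in the moduli stack of $G$-bundles on $\P^1$. We determine all of its Bernstein--Sato roots, with multiplicities, in terms of the root system. We also give an explicit bundle at which each multiplicity is attained. The case $G=SL_2$ is Lin's formula for the Hankel determinant. In general every class in $\Q/\Z$ contains as many roots, counted with multiplicity, as $G$ has positive roots. The proof realizes the powers of the theta function inside vacuum modules of the affine Lie algebra. The multiplicity of a root turns out to be the jump in the length of the Jantzen filtration when the level increases by one. We give applications to block Hankel determinants and to the Jacobians of general curves of fixed gonality.
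\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a nonconstant polynomial. Its \emph{Bernstein--Sato polynomial} $b_f(s)$ is the monic polynomial of least degree such that
\[
P(s)f^{s+1}=b_f(s)f^s
\]
for some differential operator $P(s)$ with coefficients polynomial in the variables and in $s$ \cite{Bernstein}. The roots are negative rational numbers, and their exponentials are the local monodromy eigenvalues of $f$ \cite{Kas76,Malgrange}.

The classical closed formulas for $b_f$ come from an algebraic group acting with a dense orbit. Lin \cite{Lin} recently found a formula of a different shape for the Hankel determinant $H_m=\det(x_{i+j})_{0\le i,j<m}$:
\begin{equation}\label{eq:lin}
b_{H_m}(s)=(s+1)\prod_{q=2}^m\Bigl[\Bigl(s+2-\frac1q\Bigr)
\prod_{\substack{1\le k\le q-2\\(k,q)=1}}\Bigl(s+2+\frac kq\Bigr)\Bigr].
\end{equation}
The proof uses a zeta integral and Brogan's theorem that each eigensummand of the nearby cycles is simple \cite{Brogan}. We show that \eqref{eq:lin} is the rank-one case of a formula valid for all simple groups, and that the symmetry behind it is that of a loop group. In higher rank the eigensummands are no longer simple, roots are multiple, and one class modulo $\Z$ can contain many roots.

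Let $G$ be a simple, simply connected complex algebraic group with root system $\Phi$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$. Put $N=|\Phi^+|$. We give long roots square length $2$ and write $\alpha^\vee=r_\alpha\alpha$, where $r_\alpha=2/(\alpha,\alpha)$.

The points $E_\mu$ of the smooth stack $\Bun_G$ of $G$-bundles on $\P^1$ are indexed by the dominant elements $\mu$ of the coroot lattice $Q^\vee$. The bundle $E_\xi$ specializes to $E_\mu$ exactly when $\xi\le\mu$ in the dominance order \cite{Ramanathan}. The nontrivial bundles form an irreducible divisor $\Theta$, the \emph{theta divisor}.

Let $b_\mu(s)$ be the local Bernstein--Sato polynomial at $E_\mu$ of a reduced equation of $\Theta$, computed in any smooth chart. Then $b_\xi$ divides $b_\mu$ for $\xi\le\mu$. We write $b_\Theta(s)$ for the least common multiple of all the $b_\mu(s)$. It is a formal infinite product, because $\Bun_G$ is not quasi-compact. For $G=SL_2$ the equation of $\Theta$ at $\cO(m)\oplus\cO(-m)$ is $H_m$.

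For $\kappa\in\C$ define
\begin{equation}\label{eq:nu}
\nu(\kappa)=\begin{cases}
\#\{\alpha\in\Phi^+:(\rho,\alpha)\notin\kappa\Z\},&\kappa\in\Q_{>0},\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
For an integer $q\ge1$ put $q_\alpha=q/\gcd(q,r_\alpha)$. The vectors $q_\alpha\alpha^\vee$ form a root system $R_q$, equal to $q\Phi^\vee$ or to $q\Phi$. Let $\lambda_q$ be its dominant root of minimal length, and let $\mu_q$ be the sum of its positive roots. If $G$ is simply laced, $\lambda_q$ is $q$ times the highest root and $\mu_q=2q\rho$.

\begin{theorem}\label{thm:main}
For every $G$,
\begin{equation}\label{eq:main}
b_\Theta(s)=\prod_{s_0\in\Q}(s-s_0)^{e(s_0)},\qquad
e(s_0)=\nu(s_0+h^\vee+1)-\nu(s_0+h^\vee).
\end{equation}
More precisely, let $\mu\in Q^\vee$ be dominant and let $s_0\in\Q$ have denominator $q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The multiplicity of $s_0$ as a root of $b_\mu(s)$ is at most $e(s_0)$.
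\item It equals $e(s_0)$ if $\mu\ge\mu_q$.
\item The polynomial $b_\mu(s)$ has a root in $s_0+\Z$ if and only if $\mu\ge\lambda_q$.
\end{enumerate}
\end{theorem}

For $SL_2$ we have $\lambda_q=\mu_q$, and the theorem reduces to \eqref{eq:lin}. In higher rank there are $\mu$ with $\mu\ge\lambda_q$ and $\mu\not\ge\mu_q$. At these bundles we bound the local multiplicities of the roots with denominator $q$, but do not determine them.

If $G$ is simply laced with exponents $d_1,\dots,d_\ell$, then $\#\{i:d_i\ge r\}$ positive roots have height $r$. Hence, for $p/q$ in lowest terms,
\begin{equation}\label{eq:ade}
e\Bigl(-h^\vee+\frac pq\Bigr)=\sum_{i=1}^{\ell}
\left(\left\lfloor\frac{d_i}{\max(p,1)}\right\rfloor-
\left\lfloor\frac{d_i}{\max(p+q,1)}\right\rfloor\right).
\end{equation}

For every $G$, the sum of $e(s_0)$ over a class in $\Q/\Z$ telescopes to $N$. The sum of the multiplicities in a class always bounds the nilpotency index of monodromy; see \cite{LY}. For $\Theta$ the bound is attained.

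\begin{coro}\label{cor:monodromy}
Every root of unity is an eigenvalue of the monodromy on the nearby cycles of $\Theta\subset\Bun_G$. On each eigensummand, the logarithm of the unipotent part has nilpotency index exactly $N$.
\end{coro}

We now describe the proof. Let $\theta$ be the section defining $\Theta$. After the bundles are framed on a formal disc, the functions on the complement of $\Theta$, multiplied by $\theta^s$, form the dual of the vacuum module of level $s$ for the affine Lie algebra. The section $\theta^s$ generates the vacuum module itself. Poisson summation in the Jantzen sum formula shows that, at a noncritical level $k$, the Jantzen filtration has length $\nu(k+h^\vee)$.

The main step is to run the same computation after tensoring with the basic representation. It shows that for \emph{every} section $\sigma$ in that representation, $(s-k)^{e(k)}\sigma\theta^s$ can be obtained from $\theta^{s+1}$, locally near $s=k$, by applying the enveloping algebra. This is a Bernstein equation in all charts at once. The value $k=-h^\vee-1$ is exceptional and is treated with the Feigin--Frenkel center. For the lower bound, we locate the singular vector in the last term of the Jantzen filtration. Pairing against it forces $N$ roots in each class at the bundle $E_{\mu_q}$.

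The relation between $b$-functions and highest weight modules goes back, for finite-dimensional flag varieties, to Kashiwara \cite{Kas85} and Gyoja \cite{Gyoja}. The relation between Jantzen filtrations and nearby cycles is due to Beilinson and Bernstein \cite{BB}. Gorelik and Kac \cite{GK} computed the vacuum determinant and decided when the vacuum module is simple, which in our notation is the condition $\kappa\ne0$, $\nu(\kappa)=0$. At sufficiently positive levels, submodules of the vacuum module have been compared with tensor ideals of quantum tilting modules \cite{Coulembier}. In that setting $N$ appears as a degree bound for antispherical Kazhdan--Lusztig polynomials \cite{CEO}.

Besides standard facts from \cite{Kac}, we use the Kac--Kazhdan determinant and linkage principle \cite{KK,DGK} and the description of the center at the critical level \cite{Frenkel,EF}. To find the thresholds we use theorems of Kashiwara--Tanisaki \cite{KT} and Soergel \cite{Soergel}.

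Section~\ref{sec:prelim} translates Bernstein equations into statements about vacuum modules. Section~\ref{sec:growth} contains the growth computation, and Section~\ref{sec:upper} constructs the Bernstein equations. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:proof} assembles the proof. Applications and examples are collected in Section~\ref{sec:examples}.

\section{$D$-modules and loop-group preliminaries}\label{sec:prelim}

\subsection{Affine weights}

Let $\g$ be the Lie algebra of $G$, let $W$ be the Weyl group with longest element $w_0$, and let $Q$ be the root lattice. Let $\hg\supset\g[z,z^{-1}]$ be the affine Kac--Moody algebra, with $\Lambda_0$, $\delta$ and the translations $t_\xi$ as in \cite[Chapter 6]{Kac}. Put $\cU=U(z^{-1}\g[z^{-1}])$. This is a domain, graded by $\deg z^{-1}=1$.

A weight $Y=y+\kappa\Lambda_0-d\delta$ has \emph{finite part} $y$, \emph{level} $\kappa$ and \emph{degree} $d$, and $|Y|^2=|y|^2-2\kappa d$. The finite part of $t_\xi Y$ is $y+\kappa\xi$. We only use weights with $y$ and $d$ integral.

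A vector of weight $Y-\rho-h^\vee\Lambda_0$ is said to have \emph{shifted weight} $Y$. Let $M(Y)$ and $L(Y)$ be the Verma module and the simple module of shifted highest weight $Y$. If $y-\rho$ is dominant, $V(Y)$ denotes the Weyl module, induced from the simple $\g$-module of highest weight $y-\rho$. Its character is
\[
\chi(Y)=\sum_{\tau\in W}(-1)^{l(\tau)}\ch M(\tau Y).
\]
We use this notation for all $Y$. Thus $\chi$ is alternating under $W$ and vanishes when $y$ is singular. The \emph{vacuum module} of level $\kappa-h^\vee$ is
\[
V_\kappa=V(Y_\kappa),\qquad Y_\kappa=\rho+\kappa\Lambda_0 .
\]
It is free of rank one over $\cU$. For $n\ge0$, let $L_n$ be the integrable module of highest weight $n\Lambda_0$.

Suppose that $\kappa\in\Q$ has denominator $q$, and put $p_\alpha=q_\alpha r_\alpha\kappa\in\Z$. The real roots that are integral for $Y$ are the $\gamma=\alpha+lq_\alpha\delta$ with $\alpha\in\Phi$ and $l\in\Z$. For these,
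\begin{equation}\label{eq:reflection}
(Y,\gamma^\vee)=(y,\alpha^\vee)+lp_\alpha,\qquad
s_\gamma Y\text{ has finite part }s_\alpha(y+lp_\alpha\alpha).
\end{equation}
The reflections $s_\gamma$ generate $W_q=\Z R_q\rtimes W$. Expanding in simple coroots shows that $\Z R_q=Q^\vee\cap qQ$.

A regular integral weight has length at least $|\rho|$. Consequently
\begin{equation}\label{eq:singular}
\rho-r\alpha\ \text{ is singular for all integers }0<r<(\rho,\alpha^\vee).
\end{equation}

\subsection{The sum formula}

Deforming the level of a Weyl module gives its Jantzen filtration $V(Y)=J^0\supset J^1\supset\cdots$. Each $J^i/J^{i+1}$ carries a nondegenerate contravariant form. The next formula is the affine version of Jantzen's \cite{Jantzen}; for vacuum modules it is in \cite{GK}.

\begin{prop}\label{prop:sum}
The contravariant form of $V(Y)$ is nondegenerate at generic level, and
\begin{equation}\label{eq:sum}
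\sum_{i\ge1}\ch J^iV(Y)=\sum_{(\gamma,r)}\dim\hg_\gamma\cdot\chi(Y-r\gamma).
\end{equation}
The sum runs over roots $\gamma=\alpha+j\delta$ with $\alpha\in\Phi\cup\{0\}$ and $j\ge1$, and integers $r\ge1$, such that $2(Y,\gamma)=r(\gamma,\gamma)$.
\end{prop}

\begin{proof}
Fix a nondegenerate form on $\cU_d$ with orthogonal weight spaces. Let $E$ be a $\g$-module with a contravariant form. The contravariant form on the part $\cU_d\otimes E$ of the induced module is the product form composed with an element $S\in\operatorname{End}(\cU_d)\otimes U(\g)[\kappa]$ that does not depend on $E$. The determinant of $S$ on a given weight space of $\cU_d\otimes E$ is defined for all $E$ in category $\mathcal O$, and it is multiplicative in short exact sequences.

By \cite{KK}, the determinant of the form on the weight space $M(Y)_\beta$ is a nonzero constant times
\[
\prod_{\gamma>0}\prod_{r\ge1}\bigl(2(Y,\gamma)-r(\gamma,\gamma)\bigr)^{\dim\hg_\gamma\cdot\dim M(Y-r\gamma)_\beta}.
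\]
Here $E$ is a Verma module of $\g$. By Shapovalov's formula, the factors with $\gamma\in\Phi^+$ give the determinant of the product form. So $\det S$ is the product of the factors with $j\ge1$, first for generic $y$ and then for all $y$. Each of these factors has degree one in $\kappa$.

For finite-dimensional $E$, write $[E]$ as an alternating sum of Verma modules, and replace $\gamma$ by $\tau\gamma$ in the term indexed by $\tau\in W$. The exponent $\dim M(Y-r\gamma)_\beta$ becomes the coefficient of $\beta$ in $\chi(Y-r\gamma)$. Taking orders of vanishing in $\kappa$ gives \eqref{eq:sum}.
\end{proof}

\subsection{Charts of the thick Grassmannian}

Let $X=G((z))/G[z^{-1}]$ be Kashiwara's thick affine Grassmannian. It classifies $G$-bundles on $\P^1$ trivialized on the formal disc at $z=0$, so it is a $G[[z]]$-torsor over $\Bun_G$. Let $\cL$ be the pullback of $\cO(\Theta)$ and let $\theta$ be its canonical section. We use the following standard facts; see \cite{Kas89,Faltings}.

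\begin{enumerate}[label=(\alph*)]
\item The affine Kac--Moody group acts on $\cL$ with level one. The section $\theta$ is fixed by $G[[z]]$ and by loop rotation, and $\theta^n$ generates a copy of $L_n$ in $H^0(X,\cL^n)$. Products of $n$ elements of $L_1$ span $L_n$. The open set $X_0=(\theta\ne0)$ is a torsor under $\ker(G[[z]]\to G)$.
\item For $\xi\in Q^\vee$, let $\sigma_\xi\in L_1$ be an extremal vector of weight $t_\xi\Lambda_0$. Then $X_\xi=(\sigma_\xi\neq0)$ is a translate of $X_0$, and
\[
\cO(X_\xi)=\bigcup_n\sigma_\xi^{-n}L_n=\C[x_1,x_2,\ldots].
\]
The coordinates can be chosen to be weight vectors such that the quotient of $X_\xi$ by any sufficiently deep congruence subgroup is $\operatorname{Spec}\C[x_1,\dots,x_M]$ for some $M$. These affine spaces are smooth over $\Bun_G$, and the origin maps to the bundle of type $\pm\xi$.
\item The action is infinitesimally transitive. On any $\C[x_1,\dots,x_M]$, each $\partial/\partial x_i$ agrees with an $\cO(X_\xi)$-linear combination of vector fields from $\hg$.
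\end{enumerate}

The sign in (b) is immaterial, since an automorphism of $G$ exchanges the two bundles. The equation of $\Theta$ on $X_\xi$ is
\[
f_\xi=\theta/\sigma_\xi .
\]
It is a polynomial in finitely many variables, and it has weight $-\xi$ for the maximal torus of $G$. A conjugate of loop rotation contracts $X_\xi$ to the origin, so $f_\xi$ is weighted homogeneous with positive weights. Its global Bernstein--Sato polynomial therefore equals the local one at the origin. Hence $b_{f_\mu}=b_\mu$ for dominant $\mu$.

\subsection{Powers of the theta function}\label{subsec:lattices}

Fix $\kappa\in\C$ and put
\[
k=\kappa-h^\vee,\qquad \hbar=s-k,\qquad A=\C[s]_{(\hbar)}.
\]
For $n\ge0$ consider the graded $\hg$-modules of level $s+n$
\[
\cW^n=A\otimes\cO(X_0)\,\theta^{s+n},\qquad
\cV^n=(A\otimes\cU)\,\theta^{s+n}\subset\cW^n .
\]
Let $u\mapsto\bar u$ be the Chevalley anti-involution. For $u\in A\otimes\cU$ and $\phi\in\cW^n$, take the coefficient of $\theta^{s+n}$ in the degree-zero part of $\bar u\phi$. Since $X_0$ is a torsor under the pro-unipotent group with Lie algebra $z\g[[z]]$, this pairing is perfect over $A$ in each degree. It identifies $\cW^n$ with the contragredient dual of the vacuum module over $A$.

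By Proposition~\ref{prop:sum}, the vacuum module maps injectively to its dual. So $\cV^n$ is free of rank one over $A\otimes\cU$, and $\cV^n/\hbar\cV^n=V_{\kappa+n}$. We obtain a perfect pairing
\[
\langle\ ,\ \rangle:\cV^n\times\cW^n\to A,
\]
whose restriction to $\cV^n\times\cV^n$ is the symmetric contravariant form. Thus $J^iV_{\kappa+n}$ is the image of $\cV^n\cap\hbar^i\cW^n$. By the theory of elementary divisors,
\begin{gather}
J^{a+1}V_{\kappa+n}=0\iff\hbar^a\cW^n\subset\cV^n,\label{eq:divisors}\\
\operatorname{length}_A(\cW^n/\cV^n)_d=\sum_{i\ge1}\dim(J^iV_{\kappa+n})_d.\label{eq:length}
\end{gather}

Multiplication of sections is a $\hg$-map $L_n\otimes\cW^0\to\cW^n$. Let $\Delta:\cV^n\to L_n\otimes\cV^0$ be the $\hg$-map sending $\theta^{s+n}$ to $\theta^n\otimes\theta^s$. Normalize the contravariant form on $L_n$ by $\langle\theta^n,\theta^n\rangle=1$. Then
\begin{equation}\label{eq:adjoint}
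\langle v,\sigma\phi\rangle=\langle\Delta v,\sigma\otimes\phi\rangle
\qquad(v\in\cV^n,\ \sigma\in L_n,\ \phi\in\cW^0),
\end{equation}
because both sides are contravariant and they agree for $v=\theta^{s+n}$. By the tensor identity, $L_n\otimes\cV^0$ is freely generated over $A\otimes\cU$ by $L_n\otimes\theta^s$. In particular, $\Delta$ is injective modulo $\hbar$.

Now fix $\xi$ and write $\sigma=\sigma_\xi$ and $f=f_\xi$. Let $D$ be the Weyl algebra over $A$ in $x_1,x_2,\dots$, whose elements involve only finitely many variables. It acts on $\cF=A\otimes\cO(X_\xi)[1/f]\,f^s$, and
\begin{equation}\label{eq:mult}
\mult_{s=k}b_f(s)=\min\{a\ge0:\hbar^af^s\in Df^{s+1}\}.
\end{equation}
Formal division by $\sigma^{s+n}$ embeds $\cW^n$ in $\cF$. It sends $\theta^{s+n}$ to $f^{s+n}$, and it sends $\sigma\theta^s\in\cW^1$ to $f^s$.

\begin{lemma}\label{lem:dictionary}
We have $\cV^n\subset Df^{s+n}$. Conversely, if $\phi\in\cW^0\cap Df^s$, then $\sigma^n\phi\in L_n\cV^0$ for all large $n$.
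\end{lemma}

\begin{proof}
An element $a\in\hg$ acts on $\cW^n\subset\cF$ by its vector field plus the function $(s+n)a(\sigma)/\sigma$. On any given element this agrees with an operator in $D$, which proves the first claim. By (c), the module $\cO(X_\xi)\cV^0$ is stable under every $\partial/\partial x_i$. It therefore contains $Df^s$, and the second claim follows from (b).
\end{proof}

\section{Growth of the Jantzen filtration}\label{sec:growth}

\subsection{An asymptotic rank}

For a graded module or a formal character $M$ with finite-dimensional homogeneous parts, put
\[
c_M(\varepsilon)=\frac{\sum_d\dim M_d\,\exp(-\varepsilon d)}{\sum_d\dim\cU_d\,\exp(-\varepsilon d)},
\qquad \rk M=\lim_{\varepsilon\to0^+}c_M(\varepsilon),
\]
when the limit exists. All series below converge for $\varepsilon>0$. If $Y$ has finite part $y$ and degree $d$, Weyl's dimension formula gives
\[
c_{\chi(Y)}(\varepsilon)=\Pi(y)\exp(-\varepsilon d),\qquad
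\Pi(y)=\prod_{\alpha>0}\frac{(y,\alpha)}{(\rho,\alpha)}.
\]
A module containing a free $\cU$-submodule generated in degree $d$ satisfies $c_M\ge\exp(-\varepsilon d)$. Since $\cU$ is a domain, every nonzero submodule of $V_\kappa$ therefore has rank one. For the same reason a module of rank zero is \emph{torsion}, meaning that each homogeneous element is killed by a nonzero homogeneous element of $\cU$. Torsion modules are closed under subquotients, extensions and direct sums.

Fix $q$, and let $\Gamma=\{\alpha+lq_\alpha\delta:\alpha\in\Phi,\ l\ge1\}$.

\begin{lemma}\label{lem:poisson}
If $Y$ has positive level $\kappa$ with denominator $q$, then
\[
\rk\sum_{\gamma\in\Gamma}\chi(s_\gamma Y)=N\rk\chi(Y).
\]
\end{lemma}

\begin{proof}
A weight with the same level and norm as $Y$, and with finite part $y'$, has degree $(|y'|^2-|Y|^2)/2\kappa$. Put
\[
F(y')=\Pi(y')\exp\bigl(-\varepsilon(|y'|^2-|Y|^2)/2\kappa\bigr).
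\]
This function is alternating under $W$. By \eqref{eq:reflection}, the function $c$ of the sum equals
\[
-\sum_{\alpha\in\Phi}\sum_{l\ge1}F(y+lp_\alpha\alpha)
=NF(y)-\sum_{\alpha>0}\sum_{l\in\Z}F(y+lp_\alpha\alpha).
\]
On the line $y+\mathbb R\alpha$, the function $F$ is a polynomial times a Gaussian, and it is odd about the point fixed by $s_\alpha$. Apply Poisson summation to the sum over $l\in\Z$. The zero mode vanishes by oddness. The other modes sum to $O(\exp(-C/\varepsilon))$ for some $C>0$. The limit is therefore $N\Pi(y)$.
\end{proof}

\subsection{The length of the filtration}

\begin{prop}\label{prop:length}
Let $\kappa\ne0$ and $\nu=\nu(\kappa)$. Then $J^{\nu+1}V_\kappa=0$, the module $J^\nu V_\kappa$ is simple and nonzero, and $V_\kappa/J^\nu V_\kappa$ is torsion.
\end{prop}

\begin{proof}
Imaginary roots do not contribute to \eqref{eq:sum}, because $\kappa\neq0$. If $\kappa\notin\Q$ the sum is empty. If $\kappa\in\Q_{<0}$, each term has $0<r<(\rho,\alpha^\vee)$ and vanishes by \eqref{eq:singular}. In both cases $V_\kappa$ is simple.

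Let $\kappa\in\Q_{>0}$ have denominator $q$. The right side of \eqref{eq:sum} is the sum of $\chi(s_\gamma Y_\kappa)$ over those $\gamma\in\Gamma$ with $(Y_\kappa,\gamma^\vee)>0$. The other elements of $\Gamma$ are the $\gamma=-\alpha+lq_\alpha\delta$ with
\[
r:=(\rho,\alpha^\vee)-lp_\alpha\ge0 .
\]
For these, $s_\gamma Y_\kappa$ has finite part $\rho-r\alpha$. If $r>0$, then $\chi(s_\gamma Y_\kappa)=0$ by \eqref{eq:singular}. The case $r=0$ occurs once for each $\alpha>0$ with $p_\alpha\mid(\rho,\alpha^\vee)$. As $p_\alpha$ is the numerator of $r_\alpha\kappa$, this divisibility means $(\rho,\alpha)\in\kappa\Z$. Therefore
\begin{equation}\label{eq:vacuum-sum}
\sum_{i\ge1}\ch J^iV_\kappa=\sum_{\gamma\in\Gamma}\chi(s_\gamma Y_\kappa)-(N-\nu)\chi(Y_\kappa).
\end{equation}
By Lemma~\ref{lem:poisson}, the right side has rank $\nu$. On the left all terms are nonnegative, and each nonzero term has rank one. So exactly $\nu$ of them are nonzero.

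The contravariant form on $J^\nu=J^\nu/J^{\nu+1}$ is nondegenerate. A proper nonzero submodule $S$ would give $\ch J^\nu=\ch S+\ch S^\perp$ with all three modules of rank one, which is impossible. Finally, $\rk(V_\kappa/J^\nu)=0$.
\end{proof}

\subsection{Tensoring with the basic representation}

Since $L_1$ is infinite dimensional, the next statement does not follow formally from Proposition~\ref{prop:length}.

\begin{prop}\label{prop:torsion}
For $\kappa\in\Q_{>0}$ and $\nu=\nu(\kappa)$, the module $L_1\otimes(V_\kappa/J^\nu V_\kappa)$ is torsion for the diagonal action of $\cU$.
\end{prop}

\begin{proof}
We may assume $\nu\ge1$. A module $M$ in category $\mathcal O$ is the direct sum of the generalized eigenspaces $M[a]$ of the Casimir operator. We index them so that $\ch M[a]$ is the part of $\ch M$ involving the $\ch M(Y)$ with $|Y|^2=a$ \cite[Section 9.8]{Kac}. The functor $M\mapsto M[a]$ is exact. It suffices to prove that $(L_1\otimes V_\kappa/J^\nu)[a]$ has rank zero for each $a$.

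Let $m(\eta)$ be the multiplicity of the weight $\eta$ in $L_1$. It is invariant under the affine Weyl group, so for any $w$ in that group
\[
\ch L_1\cdot\chi(wY_\kappa)=\sum_\eta m(\eta)\chi\bigl(w(Y_\kappa+\eta)\bigr).
\]
A weight $\eta$ of $L_1$ of degree $d$ satisfies $|\eta|^2\le0$ \cite[Proposition 11.4]{Kac}. Its finite part thus has length at most $\sqrt{2d}$, and
\[
|Y_\kappa+\eta|^2\le|\rho|^2+2|\rho|\sqrt{2d}-2\kappa d .
\]
Since $\kappa>0$, the set $B$ of weights $\eta$ with $|Y_\kappa+\eta|^2=a$ is finite.

Multiply \eqref{eq:vacuum-sum} by $\ch L_1$ and keep the terms of norm $a$. This gives
\[
\sum_{i=1}^{\nu}\ch(L_1\otimes J^i)[a]
=\sum_{\eta\in B}m(\eta)\Bigl(\sum_{\gamma\in\Gamma}\chi\bigl(s_\gamma(Y_\kappa+\eta)\bigr)-(N-\nu)\chi(Y_\kappa+\eta)\Bigr).
\]
The weights $Y_\kappa+\eta$ have level $\kappa+1$, which again has denominator $q$. By Lemma~\ref{lem:poisson}, the right side has rank $\nu R$, where
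\[
R=\sum_{\eta\in B}m(\eta)\rk\chi(Y_\kappa+\eta)=\rk(L_1\otimes V_\kappa)[a].
\]
Each of the $\nu$ modules on the left is contained in $(L_1\otimes V_\kappa)[a]$. Hence each has rank $R$. The case $i=\nu$ proves the claim.
\end{proof}

\section{Construction of Bernstein equations}\label{sec:upper}

We keep the notation of Section~\ref{subsec:lattices}.

\subsection{Raising the level}

\begin{prop}\label{prop:raise}
If $\kappa\ne-1$, then $e=\nu(\kappa+1)-\nu(\kappa)$ is nonnegative and
\[
\hbar^eL_1\cV^0\subset\cV^1 .
\]
\end{prop}

\begin{proof}
Write $\nu=\nu(\kappa)$ and $\nu'=\nu(\kappa+1)$. By Proposition~\ref{prop:length} and \eqref{eq:divisors}, we have $\hbar^{\nu'}\cW^1\subset\cV^1$. This settles the case $\nu=0$, so we may assume $\kappa\in\Q_{>0}$.

Let $\mathcal J=\cV^0\cap\hbar^\nu\cW^0$. The $\hbar$-adic filtration of $\cV^0/\mathcal J$ is finite, and its successive quotients are quotients of $V_\kappa/J^\nu$. By Proposition~\ref{prop:torsion}, $L_1\otimes(\cV^0/\mathcal J)$ is torsion. Hence for each nonzero homogeneous $\sigma\in L_1$ there is $0\ne u\in\cU$ with $u(\sigma\otimes\theta^s)\in L_1\otimes\mathcal J$. Multiplying the sections gives
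\begin{equation}\label{eq:u}
u(\sigma\theta^s)\in\hbar^\nu\cW^1\subset\hbar^{-e}\cV^1 .
\end{equation}

Since $\cW^1\subset\hbar^{-\nu'}\cV^1$, we can write $\sigma\theta^s=\hbar^{-a}u'\theta^{s+1}$, where $a\in\Z$ and $u'\in A\otimes\cU$ is nonzero modulo $\hbar$. As $\cU$ is a domain, $uu'$ is also nonzero modulo $\hbar$. Because $\cV^1$ is free on $\theta^{s+1}$, \eqref{eq:u} forces $a\le e$. Thus $\hbar^e\sigma\theta^s\in\cV^1$.

The choice $\sigma=\theta$ has $a=0$, so $e\ge0$. The inclusion follows because $L_1\otimes\theta^s$ generates $L_1\otimes\cV^0$.
\end{proof}

\subsection{The critical level}

At $\kappa=0$ no power of $\hbar$ carries $\cW^0$ into $\cV^0$. We obtain more operators by dividing central elements by $\hbar$, as in the usual construction of the Poisson bracket on the center \cite{Frenkel}.

\begin{prop}\label{prop:critical}
If $\kappa=0$, then $\cW^0\subset Df_\xi^s$ for every $\xi\in Q^\vee$.
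\end{prop}

\begin{proof}
Write $f=f_\xi$, and let $d_1,\dots,d_\ell$ be the exponents of $\g$. Let $Z\subset V_0$ be the algebra of $\g[z]$-invariants. By the Feigin--Frenkel theorem \cite{Frenkel}, $Z$ is a polynomial algebra with one generator of degree $j$ for each pair $(i,j)$ with $j>d_i$. The module $V_0$ is free over $Z$, since this holds for the associated graded rings \cite[Theorem A.4]{EF}. Let $\mathfrak m\subset Z$ be the augmentation ideal.

Let $S\in\mathfrak m$ be homogeneous, and regard it as an element of $\cU$. Let $\widehat S$ be the constant term of its vertex operator. This is a sum of normally ordered monomials of bounded length. It acts on every $\hg$-module in which each vector is killed by some $z^j\g[z]$. On the vectors killed by a fixed $z^j\g[z]$, it agrees with a fixed element of $U(\hg)$. At the critical level it commutes with $\g[z,z^{-1}]$, and on $V_0$ it is multiplication by $S$.

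\emph{Step 1: $\hbar^{-1}\widehat S$ preserves $\cW^0$.}
The module $\cW^0/\hbar\cW^0$ is dual to $V_0$, so each of its nonzero submodules contains the vector of degree zero. The image of $\widehat S$ is a submodule concentrated in positive degrees. Hence it is zero.

\emph{Step 2: $\hbar^{-1}\widehat S$ preserves $Df^s$.}
The module $\cF$ is the localization of $\cW^0$ at $1/f\in\cO(X_0)$. The operator $\widehat S$ acts on it as a differential operator of finite order. Such an operator is determined by its restriction to the module before localization, so Step 1 shows that $\widehat S$ vanishes on $\cF/\hbar\cF$.

Take $M$ so large that $f\in\C[x_1,\dots,x_M]$. On $A[x_1,\dots,x_M,1/f]f^s$, the operator $\widehat S$ agrees with an element of $U(\hg)$. It therefore agrees there with some $P\in D$ that differentiates only in $x_1,\dots,x_M$. Modulo $\hbar$, the operator $P$ kills $\C[x_1,\dots,x_M]f^k$, so its coefficients vanish. Thus $P\in\hbar D$. Every element of $Df^s$ involves finitely many variables, and Step 2 follows.

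\emph{Step 3: comparison of lengths.}
Let $\cW'=\cW^0\cap Df^s$. It contains $\cV^0$ and is stable under all the $\hbar^{-1}\widehat S$. In each degree $d$, choose a basis of $V_0$ adapted to the filtration by the $\mathfrak m^iV_0$, whose members at step $i$ have the form $S_1\cdots S_iv$. Their lifts $\widehat S_1\cdots\widehat S_i\tilde v$ form an $A$-basis of $\cV^0_d$, and the lifts at step $i$ are divisible by $\hbar^i$ in $\cW'$. Hence
\[
\operatorname{length}_A(\cW'/\cV^0)_d\ge\sum_{i\ge1}\dim(\mathfrak m^iV_0)_d .
\]
By freeness, the generating series of the right side in a variable $T$ is the Hilbert series of $\cU$ multiplied by
\begin{equation}\label{eq:critical-series}
\sum_{i=1}^\ell\sum_{r>d_i}\frac{T^r}{1-T^r}.
\end{equation}

We compare this with \eqref{eq:sum} at $\kappa=0$. The imaginary roots contribute $\ell\sum_{j,r\ge1}T^{jr}$. A real root $\alpha+j\delta$ occurs exactly when $\alpha>0$, with $r=(\rho,\alpha^\vee)$. It contributes $-T^{jr}$, because $\rho-r\alpha=s_\alpha\rho$. There are $\#\{i:d_i\ge r\}$ positive coroots of height $r$, so the total is again \eqref{eq:critical-series}. By \eqref{eq:length}, $\cW'=\cW^0$.
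\end{proof}

\section{From singular vectors to roots}\label{sec:lower}

In this section all levels $\kappa$ are positive with denominator $q$. If $\kappa>h^\vee$, then $Y_\kappa$ is strictly dominant and $\nu(\kappa)=N$, because $0<(\rho,\alpha)\le h^\vee-1$ for $\alpha>0$.

\subsection{A lower bound in one chart}

\begin{prop}\label{prop:lower}
Let $\kappa>h^\vee$, and let $w=t_\xi\tau\in W_q$ with $\tau\in W$. Suppose that for all large $n$ the module $J^iV_{\kappa+n}$ contains a nonzero singular vector of shifted weight $wY_{\kappa+n}$. If $\hbar^a\cW^0\subset Df_\xi^s$ with $a\ge0$, then $a\ge i$.
\end{prop}

\begin{proof}
Write $\sigma=\sigma_\xi$. Applying Proposition~\ref{prop:raise} at $\kappa,\kappa+1,\dots$ gives $L_n\cV^0\subset\cV^n$ for all $n$. Let $\mathcal E\subset\cW^0$ be the weight space that specializes to the shifted weight $wY_\kappa$. It has finite rank over $A$. By Lemma~\ref{lem:dictionary}, for all large $n$,
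\begin{equation}\label{eq:E}
\hbar^a\sigma^n\mathcal E\subset\cV^n .
\end{equation}
Fix such an $n$, and let $v'\in J^iV_{\kappa+n}$ be the singular vector in the hypothesis.

The vector $\Delta v'\in L_n\otimes V_\kappa$ is nonzero and singular. Decompose it according to the weight of the second factor, and take a nonzero component for which that weight is maximal. The second factors of this component are singular vectors of $V_\kappa$. By linkage, their shifted weight is $w'Y_\kappa$ for some $w'\in W_q$. The first factors then have weight $\eta=wY_{\kappa+n}-w'Y_\kappa$. Now
\[
w^{-1}\eta=n\Lambda_0+(Y_\kappa-w^{-1}w'Y_\kappa)
\]
is a weight of $L_n$, so it is at most $n\Lambda_0$. Since $Y_\kappa$ is dominant, the bracket is a sum of positive roots. Hence the bracket is zero and $\eta=nt_\xi\Lambda_0$. This extremal weight space is spanned by $\sigma^n$. So the component is $\sigma^n\otimes v$, with $v\neq0$ of shifted weight $wY_\kappa$.

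Choose $\phi\in\mathcal E$ with $\langle v,\phi\rangle\ne0$ modulo $\hbar$, and lift $v'$ to $\tilde v\in\cV^n\cap\hbar^i\cW^n$. By \eqref{eq:adjoint}, $\langle\tilde v,\sigma^n\phi\rangle$ is a unit of $A$. On the other hand, the symmetry of the form gives $\langle\tilde v,\cV^n\rangle\subset\hbar^iA$. By \eqref{eq:E}, $\hbar^a\in\hbar^iA$.
\end{proof}

\subsection{The two singular vectors}

Let $\kappa>h^\vee$. The group $W_q$ acts on finite parts as the affine reflection group with walls $(y,\alpha^\vee)\in p_\alpha\Z$, and $\rho$ lies in the fundamental alcove. The simple reflections are those of $W$ together with
\[
s_*=t_{\lambda_q}s_{\lambda_q}.
\]
Put $w_q=t_{\mu_q}w_0$. We use two results on the Kazhdan--Lusztig polynomials $P_{w',w}$ of $W_q$. The first is \cite[Theorem 1.1]{KT}, which applies because $Y_\kappa$ is rational and strictly dominant of positive level:
\begin{equation}\label{eq:KT}
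[M(w'Y_\kappa):L(wY_\kappa)]=P_{w',w}(1)\qquad(w',w\in W_q).
\end{equation}
The second is
\begin{equation}\label{eq:Soergel}
\sum_{\tau\in W}(-1)^{l(\tau)}P_{\tau,w_q}(1)=1 .
\end{equation}
In the notation of \cite{Soergel}, the left side is the value at $v=1$ of the antispherical polynomial $n_{A,\hat A}$, where $A$ is the fundamental alcove and $\hat A=w_qA$. The diagonal case of \cite[Theorem 5.1]{Soergel} states that $n_{A,\hat A}=v^{l(w_0)}$.

\begin{lemma}\label{lem:first}
For $\kappa>h^\vee$, the module $J^1V_\kappa$ contains a nonzero singular vector of shifted weight $s_*Y_\kappa$.
\end{lemma}

\begin{proof}
By \cite{KK}, $M(Y_\kappa)$ contains a singular vector of this shifted weight. The kernel of $M(Y_\kappa)\to V_\kappa$ is the sum of the $M(s_\alpha Y_\kappa)$ over the simple roots $\alpha\in\Phi$. By \eqref{eq:KT}, none of these has $L(s_*Y_\kappa)$ as a composition factor. So the vector survives in $V_\kappa$. It has positive degree, and hence lies in the maximal submodule $J^1$.
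\end{proof}

The next proof is modelled on the description of the projective cover of the trivial module of a quantum group as a summand of the tensor square of the Steinberg module.

\begin{prop}\label{prop:socle}
Fix $\kappa_0>0$ with denominator $q$. For $\kappa=\kappa_0+n$ and all large integers $n$,
\[
J^NV_\kappa\simeq L(w_qY_\kappa).
\]
\end{prop}

\begin{proof}
By \eqref{eq:KT} and \eqref{eq:Soergel}, $L(w_qY_\kappa)$ is a composition factor of $V_\kappa$. By Proposition~\ref{prop:length}, every composition factor other than $J^N$ is torsion. It therefore suffices to embed $L(w_qY_\kappa)$ in a free $\cU$-module.

\emph{Step 1: a simple Weyl module.}
Let $p_\alpha=q_\alpha r_\alpha\kappa_0$, and set
\[
y^\circ=\frac{\kappa_0\mu_q}2=\frac12\sum_{\alpha>0}p_\alpha\alpha,\qquad Y^\circ=y^\circ+\kappa_0\Lambda_0 .
\]
Then $y^\circ$ is the Weyl vector of the root system $\{p_\alpha\alpha\}$. So $(y^\circ,\alpha^\vee)$ is a positive multiple of $p_\alpha$ for each $\alpha>0$. In particular, $y^\circ-\rho$ is dominant integral.

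Write $\chi[y]$ for $\chi(Y)$, where $Y$ has finite part $y$ and the same level and norm as $Y^\circ$. Fix $\alpha>0$. By \eqref{eq:reflection}, the roots $\alpha+j\delta$ contribute $-\sum_{l\ge1}\chi[y^\circ+lp_\alpha\alpha]$ to \eqref{eq:sum}. For the roots $-\alpha+j\delta$, the integer $r$ runs once through all positive multiples of $p_\alpha$. These roots contribute $\sum_{l\ge1}\chi[y^\circ+lp_\alpha\alpha]$. The contributions cancel, so $V(Y^\circ)$ is simple.

\emph{Step 2: a self-dual free module.}
For large $n$, the weight $\Lambda=n\Lambda_0+y^\circ-\rho$ is dominant integral. Let $L_\Lambda$ be the integrable module with this highest weight, and put
\[
P=L_\Lambda\otimes V(Y^\circ).
\]
This module is self-dual. By the tensor identity it is free over $\cU$. It also has an increasing filtration whose $d$-th quotient is a direct sum of Weyl modules generated in degree $d$. Its character is $\sum_\eta\chi(Y^\circ+\eta)$, summed over the weights of $L_\Lambda$ with multiplicity.

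Let $P'$ be the summand of $P$ in the block of $Y_\kappa$ \cite{DGK}. Its character is the subsum over those $\eta$ with $Y^\circ+\eta\in W_qY_\kappa$. We have $Y_\kappa=Y^\circ+w_0\Lambda$ and $w_qY^\circ=Y^\circ$. So the extremal weight $\eta=w_qw_0\Lambda$ contributes the term $\chi(w_qY_\kappa)$ exactly once.

\emph{Step 3: this term has the largest degree.}
Suppose that $Y^\circ+\eta=t_\xi\tau Y_\kappa$, with $\xi\in\Z R_q$ and $\tau\in W$. The inequality $|\eta|^2\le|\Lambda|^2$ reads
\[
|t_\xi\tau Y_\kappa-Y^\circ|^2\le|Y_\kappa-Y^\circ|^2 .
\]
Equivalently, $(t_\xi\tau Y_\kappa,Y^\circ)\ge(Y_\kappa,Y^\circ)$. Thus the inequality persists after each weight is divided by its level. The differences then have level zero, so their norms are those of their finite parts. We get
\begin{equation}\label{eq:ball}
\Bigl|\xi-\frac{\mu_q}2+\frac{\tau\rho}\kappa\Bigr|\le\Bigl|\frac{\mu_q}2-\frac\rho\kappa\Bigr| .
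\end{equation}
Since $\xi$ lies in a fixed lattice, for large $\kappa$ this forces $|\xi-\mu_q/2|\le|\mu_q/2|$. Finitely many $\xi$ satisfy this, and each has either $\xi=\mu_q$ or $|\xi|<|\mu_q|$.

If $\xi=\mu_q$, then \eqref{eq:ball} gives $(\tau\rho,\mu_q)\le-(\rho,\mu_q)$, so $\tau=w_0$. If $|\xi|<|\mu_q|$, then $|\kappa\xi+\tau\rho|<|\kappa\mu_q-\rho|$ for large $\kappa$. In that case $t_\xi\tau Y_\kappa$ has smaller degree than $w_qY_\kappa$.

It follows that the filtration of $P'$ is finite, and that its last quotient is $V(w_qY_\kappa)$. Hence $L(w_qY_\kappa)$ is a quotient of $P$. By self-duality it is also a submodule of $P$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Take $\kappa=s_0+h^\vee$ and $f=f_\mu$. If $\kappa\ne-1$, Proposition~\ref{prop:raise} gives $\hbar^{e(s_0)}\sigma_\mu\theta^s\in\cV^1$. By Lemma~\ref{lem:dictionary}, $\hbar^{e(s_0)}f^s\in Df^{s+1}$, and \eqref{eq:mult} gives the bound.

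It remains to treat $s_0=-h^\vee-1$, where $e(s_0)=0$. Apply Proposition~\ref{prop:critical} to $\sigma_\mu\theta^{s-1}\in\cW^0$. It gives $f^{s-1}\in Df^s$ after localization at $s=-h^\vee$. So $-h^\vee-1$ is not a root.

(ii) Choose $\kappa>h^\vee$ with $k=\kappa-h^\vee\in s_0+\Z$. Let $a_\mu$ be the number of roots of $b_\mu$ in $s_0+\Z$, counted with multiplicity. Iterating the Bernstein equation gives
\[
b_\mu(s-1)\cdots b_\mu(s-j)f_\mu^{s-j}\in Df_\mu^s .
\]
Hence
\begin{equation}\label{eq:iterate}
\hbar^{a_\mu}f_\mu^{s-j}\in Df_\mu^s\quad(j\ge0),\qquad\text{and so}\qquad
\hbar^{a_\mu}\cW^0\subset Df_\mu^s .
\end{equation}
Propositions~\ref{prop:lower} and~\ref{prop:socle}, with $w=w_q$, give $a_{\mu_q}\ge N$. The upper bounds in (i) add up to $N$ over the class $s_0+\Z$. So each of them is attained at $\mu_q$. For $\mu\ge\mu_q$, use (i) and the divisibility $b_{\mu_q}\mid b_\mu$. This proves (ii), and with it \eqref{eq:main}.

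(iii) By \eqref{eq:iterate}, Proposition~\ref{prop:lower} and Lemma~\ref{lem:first}, we have $a_{\lambda_q}\ge1$. Hence $a_\mu\ge1$ for $\mu\ge\lambda_q$.

Conversely, suppose $a_\mu\ge1$. By \cite{Malgrange}, a primitive $q$-th root of unity is a monodromy eigenvalue on the cohomology of the Milnor fiber of $\Theta$ at some $E_\xi$ with $0\ne\xi\le\mu$. Let $c$ be the largest integer with $\xi\in cQ$. The torus of the adjoint group acts linearly on the chart $X_\xi$, and it has a cocharacter for which $f_\xi$ has weight $c$. The value of this cocharacter at $\exp(2\pi\mathrm i/c)$ realizes the monodromy at the origin. So $q$ divides $c$, and $\xi\in Q^\vee\cap qQ=\Z R_q$. The dominant root of minimal length is the least nonzero dominant element of a root lattice. Therefore $\mu\ge\xi\ge\lambda_q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monodromy}]
Keep the notation of (ii), with $f=f_\mu$. The eigensummand for $\exp(-2\pi\mathrm ik)$ corresponds to $Df^{s-j}/Df^{s+j}$ for large $j$, and the logarithm of the unipotent monodromy is a nonzero multiple of $\hbar$ \cite{BB,Wu}. Since $k>0$ and all roots are negative, $Df^{s+j}=Df^s$. For large $j$ we also have $Df^{s-j}=\cF\supset\cW^0$. By \eqref{eq:iterate} and (i), the nilpotency index is at most $N$ in every chart. For $\mu=\mu_q$ it is at least $N$, by Propositions~\ref{prop:lower} and~\ref{prop:socle}.
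\end{proof}

\section{Applications and examples}\label{sec:examples}

Write $e_n$ for the function $e$ of the group $SL_n$. It is given by \eqref{eq:ade}, with $h^\vee=n$ and exponents $1,\dots,n-1$. For this group $\Theta$ is cut out by the determinant of the cohomology of $E(-1)$, and
\[
\lambda_q=q(1,0,\dots,0,-1),\qquad \mu_q=q(n-1,n-3,\dots,1-n).
\]

\subsection{Block Hankel determinants}

\begin{coro}\label{cor:block}
Let $H_{m,n}=\det(B_{i+j})_{0\le i,j<m}$, where $B_0,\dots,B_{2m-2}$ are generic $n\times n$ matrices. Let $s_0\in\Q$ have denominator $q$. Then $b_{H_{m,n}}(s)$ has a root in $s_0+\Z$ if and only if $q\le m$. The multiplicity of $s_0$ is at most $e_{2n}(s_0)$, with equality if $q(2n-1)\le m$.
\end{coro}

\begin{proof}
The extensions $0\to\cO(-m)^n\to E\to\cO(m)^n\to0$ form a versal deformation of the split bundle. The connecting map $H^0(\cO(m-1))^n\to H^1(\cO(-m-1))^n$ is the block Hankel matrix. By homogeneity, $b_{H_{m,n}}=b_\mu$ for $SL_{2n}$ and $\mu=(m,\dots,m,-m,\dots,-m)$. Comparing partial sums, $\mu\ge\lambda_q$ means $m\ge q$, and $\mu\ge\mu_q$ means $m\ge q(2n-1)$.
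\end{proof}

For $n=1$ the group is $SL_2$. Then $\nu(\kappa)=1$ for positive rational $\kappa$ not of the form $1/q$, and $\nu(\kappa)=0$ otherwise. Thus $\nu(\kappa+1)-\nu(\kappa)=1$ exactly when $\kappa=1/q$, or $\kappa=-k/q$ in lowest terms with $1\le k\le q-2$. Substituting $s=\kappa-2$ gives Lin's formula \eqref{eq:lin}.

\subsection{Theta divisors of Jacobians}

For a Petri-general curve, the theta divisor is locally a generic determinant \cite{Budur}. Theorem~\ref{thm:main} applies to general curves of any gonality.

\begin{coro}\label{cor:jacobian}
Let $\pi:C\to\P^1$ be a general cover of degree $n\ge3$ and genus $g\ge2$. Let $b_C(s)$ be the Bernstein--Sato polynomial of the theta divisor of its Jacobian, and let $s_0\in\Q$ have denominator $q$. Then $b_C$ has a root in $s_0+\Z$ if and only if $g>2(n-1)(q-1)$. The multiplicity of $s_0$ is at most $e_n(s_0)$, with equality if
\[
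g\ge\frac{q(n^3-n)}3-\binom n2 .
\]
\end{coro}

\begin{proof}
For $L\in\operatorname{Pic}^{g-1}(C)$, the bundle $E=(\pi_*L)(1)$ has degree zero, and $E(-1)$ has the same cohomology as $L$. Locally on $\operatorname{Pic}^{g-1}(C)$ we obtain a map to $\Bun_{SL_n}$ that pulls $\Theta$ back to the theta divisor.

Larson \cite[Theorem 1.2 and its proof]{Larson} shows that $H^1(\cO_C)\to H^1(\operatorname{End}E)$ is onto for every $L$, so this map is smooth. She also shows that the splitting type $\mu$ occurs exactly when
\[
u(\mu):=h^1(\operatorname{End}E_\mu)\le g .
\]
Hence $b_C$ is the least common multiple of the $b_\mu$ with $u(\mu)\le g$. The codimension $u(\mu)$ increases with $\mu$. A direct computation gives $u(\lambda_q)=2(n-1)(q-1)+1$ and $u(\mu_q)=q(n^3-n)/3-\binom n2$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{The first factors}

For $SL_3$, the factors of \eqref{eq:main} with denominator at most three are
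\[
(s+1)(s+2)^2\cdot(s+\tfrac52)^3\cdot(s+\tfrac73)(s+\tfrac83)^3(s+\tfrac{10}3)^2 .
\]
As a check, the equation of $\Theta$ at $\cO(2)\oplus\cO\oplus\cO(-2)$ is $x_0x_2-x_1^2+x_1y_1y_2$. After completing the square, it is the sum of $y_1^2y_2^2$ and a nondegenerate quadratic form in three other variables. The Thom--Sebastiani formula then gives
\[
b_{(2,0,-2)}(s)=(s+1)(s+2)^2(s+\tfrac52).
\]
Here $(2,0,-2)=\mu_1=\lambda_2$. As Theorem~\ref{thm:main} predicts, the integer roots have their full multiplicities, and a root with denominator two has appeared.

For two exceptional groups, the largest roots are given by
\begin{align*}
G_2:&\quad(s+1)(s+\tfrac73)(s+\tfrac52)(s+\tfrac83)(s+3)^2\cdots,\\
E_8:&\quad(s+1)(s+7)(s+11)(s+13)(s+\tfrac{31}2)(s+16)\cdots.
\end{align*}

\end{document}
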